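\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pl}{\mathrm{Pl}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\SL}{\mathrm{SL}}

\title[Positivity of Plethysm Coefficients]{Positivity of Plethysm Coefficients and the Lowest Invariants of Forms of Odd Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Plethysm coefficients describe how a composition of two Schur functors decomposes. Deciding whether one of them vanishes is NP-hard, even when the inner functor has degree three. We prove that for $\mu\vdash D$, $\nu\vdash d$ and $\lambda\vdash n=Dd$, the Schur function $s_\lambda$ occurs in $s_\nu[s_\mu]$ whenever $h(\nu)h(\lambda)^D\le c_Dn^D/\log n$, where $h$ is the largest hook length. In this range we also give a convergent expansion for the logarithm of the coefficient. The range is optimal up to the constant and the logarithm, and the logarithm is not needed for rectangles. As an application, we determine the lowest degree of an invariant of forms of degree $D$ in $m$ variables, for every odd $D\ge3$ and all sufficiently large $m$. The odd case was left open by work of Howe and of B\"urgisser and Ikenmeyer. The proof resembles a strategy of Nissim for Weingarten functions: mergers of cycles are treated as defects, and their cost is averaged along a Markov process.
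\end{abstract}
\maketitle

\section{Introduction and Main Results}

\subsection{Introduction}

For partitions $\mu\vdash D$, $\nu\vdash d$ and $\lambda\vdash n=Dd$, the \textit{plethysm coefficient}
\[
\Pl(\lambda;\nu,\mu):=\langle s_\nu[s_\mu],s_\lambda\rangle
\]
is the multiplicity of the Schur functor $S_\lambda$ in $S_\nu\circ S_\mu$. Finding a combinatorial rule for these numbers is Problem 9 on Stanley's list \cite{Sta00}. Their positivity and size matter in geometric complexity theory \cite{BIP19}, and the survey \cite{Pan23} discusses the open questions.

The oldest of these questions come from invariant theory. The number $\Pl((k^m);(d),(D))$ is the dimension of the space of degree $d$ polynomials on $\mathrm{Sym}^D\C^m$ which are invariant under $\SL_m$. Let $e(D,m)$ be the lowest degree of a nonconstant invariant. Howe \cite{How87} showed that $e(D,m)\ge m$, with equality for $m\ge2$ exactly when $D$ is even. In that case the invariant goes back to Cayley. B\"urgisser and Ikenmeyer \cite{BI17} studied $e(D,m)$ under the name \textit{generic minimal degree}. They found that $e(D,D)=D+1$ for odd $D$, and left the general odd case open.

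One should not expect a simple criterion covering all plethysm coefficients, since deciding positivity is NP-hard already for $D=3$ \cite{FI20}. The known positivity theorems concern special shapes, such as partitions with even parts \cite{BCI11}, partitions with a very long first row \cite{BIP19}, and constituents which are extremal in the dominance order \cite{PW19}. Asymptotics have been studied for fixed $d$ and $D\to\infty$ \cite{KM16}. To our knowledge, no earlier result covers all shapes with $O(\sqrt n)$ rows and columns when $D$ is fixed and $d\to\infty$. The closest work we know is that of Slonim \cite{Slo26} on Kronecker coefficients. He finds their asymptotics when all three dimensions are at least $\sqrt{n!}\,e^{-O(\sqrt n)}$, and for three staircases or three squares.

Our starting point is the expression of $\Pl(\lambda;\nu,\mu)$ as a character sum over the wreath product $S_D\wr S_d$. Writing $f^\lambda$ for the dimension of the irreducible representation of $S_n$ indexed by $\lambda$, the identity element contributes
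\begin{equation}\label{eq:main-term}
\mathcal M(\lambda;\nu,\mu):=\frac{f^\lambda f^\nu (f^\mu)^d}{d!\,(D!)^d}.
\end{equation}
Strong bounds on individual characters are available, due to F\'eray and \'Sniady \cite{FS11} and to Teyssier \cite{Tey26}. However, adding up such bounds over the other group elements gives a total far larger than \eqref{eq:main-term}. A lower bound has to account for cancellation. Normalized characters are approximately multiplicative over disjoint cycles \cite{Bia98,Sni06}, so the sum should be close to an exponential. The difficulty is to control the failure of multiplicativity when the number of cycles is proportional to $n$.

Our strategy resembles that of Nissim's sharp estimate for Weingarten functions \cite{Nis25}, which builds on \cite{CM17}. There too the leading term is a product over cycles, and the corrections come from \textit{defects}, steps in which the cycle containing a pivot merges with another cycle. Nissim cuts each term at its first defect. He then replaces the worst case length of the cycles involved by its expectation along a Markov process in which long cycles break up. Our argument has a similar shape, with an interpolation formula of Brydges and Federbush \cite{BF78} supplying the decomposition and the process. Unlike the path counts in \cite{Nis25}, our sums have signs, so we cannot use the estimates of that paper. We bound the terms with given defects by an operator norm on fermionic Fock space instead.

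\subsection{Main Results and Discussion}

Let $h(\lambda):=\lambda_1+\lambda_1'-1$ be the largest hook length of $\lambda$, and let $v(\lambda)$ be its number of distinct parts. Throughout the paper $\mu\vdash D$, $\nu\vdash d$, $\lambda\vdash n=Dd$, and
\[
L:=1+\log_2\max\{v(\lambda),v(\nu)\}.
\]
Thus $L\le1+\log_2n$, and $L=1$ when $\lambda$ and $\nu$ are rectangles.

\begin{theorem}\label{thm:positivity}
For every $D\ge2$ there is a constant $c_D>0$ such that $\Pl(\lambda;\nu,\mu)>0$ whenever
\[
L\,h(\nu)\,h(\lambda)^D\le c_D\,n^D.
\]
\end{theorem}

In particular, suppose $D\ge3$ and no row or column of $\lambda$ is longer than a small multiple of $n^{1-1/D}(\log n)^{-1/D}$. Then $s_\lambda$ occurs in $s_\nu[s_\mu]$ for every $\mu\vdash D$ and every $\nu\vdash d$.

\begin{remark}
For each $\mu$, the theorem fails if $c_D$ is replaced by $2^{D+1}$. Take $d=2k^D$ and $\nu=(1^d)$, and let $\lambda$ be the rectangle of size $n$ with $k$ rows. Then $L=1$ and $h(\lambda)\le2n/k$, so $h(\nu)h(\lambda)^D\le2^{D+1}n^D$. The coefficient vanishes because $\Lambda^d(S_\mu\C^k)=0$. We do not know whether the factor $L$ can be removed.
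\end{remark}

Theorem \ref{thm:positivity} follows from an asymptotic formula. In \eqref{eq:Z} we define an explicit polynomial $Z(z)=1+\zeta_1z+\zeta_2z^2+\cdots$ with $\Pl=\mathcal M\cdot Z(1)$. The coefficient $\zeta_r$ collects the elements of $S_D\wr S_d$ which act nontrivially on exactly $r$ cycles of blocks. Define $b_j$ by $\log Z(z)=\sum_{j\ge1}b_jz^j$, so that $b_1=\zeta_1$, $b_2=\zeta_2-\zeta_1^2/2$, and so on.

\begin{theorem}\label{thm:expansion}
For every $D\ge2$ there is a constant $C_D$ with the following property. Set
\[
\delta:=\max\bigg\{\frac{h(\lambda)}{n},\ \frac{h(\nu)h(\lambda)^D}{n^D}\bigg\}.
\]
If $C_DL\delta<1$, then
\[
\Pl(\lambda;\nu,\mu)=\mathcal M(\lambda;\nu,\mu)\exp\bigg(\sum_{j\ge1}b_j\bigg),\qquad |b_j|\le C_D\,d\,\delta\,(C_DL\delta)^{j-1}.
\]
\end{theorem}

\begin{remark}
If $D\ge3$ is fixed and $h(\lambda)=O(\sqrt n)$, then $\delta=O(n^{-1/2})$ for every $\nu$. Hence $\Pl=\mathcal M\,e^{O(\sqrt n)}$, and more precisely $\Pl=(1+o(1))\,\mathcal M\,e^{b_1+b_2}$, uniformly in $\mu$ and $\nu$.
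\end{remark}

Both theorems are proved in Section \ref{sec:plethysm}. In Section \ref{sec:forms} we apply them to invariants.

\begin{theorem}\label{thm:forms}
For every odd $D\ge3$ there is an $m_0(D)$ such that for all $m\ge m_0(D)$,
\[
e(D,m)=\frac{mk}{D},
\]
where $k$ is the least positive integer satisfying the following conditions:
\begin{enumerate}
\item[(i)] $D$ divides $mk$;
\item[(ii)] $\binom{k-1}{D-1}\ge m$;
\item[(iii)] if $D=3$ and $\binom{k-1}{2}-m\in\{2,3\}$, then $k$ is even.
\end{enumerate}
In particular, $e(D,m)\sim D^{-1}((D-1)!)^{1/(D-1)}\,m^{D/(D-1)}$ as $m\to\infty$.
\end{theorem}

\begin{remark}
For cubics in $2$, $3$ and $4$ variables the formula gives the classical values $4$, $4$ and $8$. Some restriction on $m$ is nevertheless necessary. For $(D,m)=(5,999)$ the conditions give $k=15$, and by Lemma \ref{lm:reflection} an invariant with this $k$ would produce an invariant of degree $6$ of the binary quintic, which does not exist. We have not made $m_0(D)$ explicit.
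\end{remark}

For large $m$, the proof gives an invariant of degree $mk/D$ whenever (i)--(iii) hold and $m/\binom{k-1}{D-1}$ is within a small constant of $0$ or of $1$. The intermediate ratios are not covered by our argument.

\section{Notation and Background}

\subsection{Partitions and Characters}

We write $[K]=\{1,\dots,K\}$ and $(n)_K=n(n-1)\cdots(n-K+1)$. A partition is identified with its set of boxes $(i,\alpha)$, where $i$ is the row and $\alpha$ the column. For a partition $\kappa$, we let $\ell\kappa$ be the partition with parts $\ell\kappa_j$, and $z_\kappa$ the order of the centralizer of a permutation of cycle type $\kappa$. We use three standard facts. The first two are in \cite[I.7, I.8]{Mac95}, and the third follows from Schur--Weyl duality and \cite{VO05}.

\smallskip
\noindent\textbf{Fact 1.} The power sums satisfy $s_\mu=\sum_{\kappa\vdash D}z_\kappa^{-1}\chi^\mu(\kappa)p_\kappa$, $p_\ell[p_\kappa]=p_{\ell\kappa}$, and $\langle p_\rho,s_\lambda\rangle=\chi^\lambda(\rho)$.

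\smallskip
\noindent\textbf{Fact 2.} If $D$ is odd, then $\Pl(\lambda;\nu,\mu)=\Pl(\lambda';\nu',\mu')$.

\smallskip
\noindent\textbf{Fact 3.} Label the factors of $(\C^N)^{\otimes(q+1)}$ by $0,\dots,q$. The eigenvalues of the Jucys--Murphy element $(0\,1)+\dots+(0\,q)$ on this space are contents $\alpha-i$ of boxes with $i\le N$. In particular they are at least $1-N$.

\smallskip
If $\pi\in S_K$ has cycle lengths $\ell_1,\dots,\ell_r$, some of which may equal $1$, we regard it as an element of $S_n$ and put
\[
\Sigma_{\ell_1,\dots,\ell_r}(\lambda):=(n)_K\,\frac{\chi^\lambda(\pi)}{f^\lambda}.
\]
This is defined to be $0$ if $K>n$. We will need the Stanley--F\'eray formula in the following form.

\begin{theorem}\cite[Theorem 2]{FS11}\label{thm:SF}
For $\pi$ as above and $K\le n$,
\[
\Sigma_{\ell_1,\dots,\ell_r}(\lambda)=\sum_{\substack{\sigma_1,\sigma_2\in S_K\\ \sigma_1\sigma_2=\pi}}\sgn(\sigma_1)\,N^\lambda(\sigma_1,\sigma_2).
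\]
Here $N^\lambda(\sigma_1,\sigma_2)$ counts all maps $t\mapsto(i_t,\alpha_t)$ from $[K]$ to $\lambda$ with $\alpha\circ\sigma_1=\alpha$ and $i\circ\sigma_2=i$.
\end{theorem}

\subsection{Characters as Grassmann Integrals}

Let $\mathcal B$ be the disjoint union of the boxes of $\lambda$ and the boxes of $\nu$. Consider the exterior algebra with anticommuting generators $\psi_b^v,\bar\psi_b^v$, where $b\in\mathcal B$ and $v\in[r]$. We call $v$ the \textit{copy} of the generator.

\begin{definition}
For a symmetric $r\times r$ matrix $x$, let $\langle\cdot\rangle_x$ be the linear functional with $\langle1\rangle_x=1$ and
\begin{equation}\label{eq:wick}
\big\langle\psi^{v_1}_{b_1}\bar\psi^{w_1}_{c_1}\cdots\psi^{v_K}_{b_K}\bar\psi^{w_K}_{c_K}\big\rangle_x=\det\big[\mathbf 1_{b_s=c_t}\,x_{v_sw_t}\big]_{s,t\in[K]},
\end{equation}
which vanishes on monomials with unequal numbers of barred and unbarred generators. When $r=1$ and $x=1$, we omit the copy and the subscript.
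\end{definition}

Equivalently, $\langle F\rangle_x$ is the constant term of $\exp(\sum_{v,w}x_{vw}\Delta_{vw})F$, where $\Delta_{vw}=\sum_{b}\partial_{\bar\psi_b^w}\partial_{\psi_b^v}$ with left derivatives. The $\Delta_{vw}$ commute with each other. For $v\ne w$ we call $M_{vw}:=\Delta_{vw}+\Delta_{wv}$ a \textit{merger operator}. The following properties are immediate from these two descriptions.
\begin{enumerate}
\item[(G1)] For $v\ne w$, the derivative of $\langle F\rangle_x$ in the entry $x_{vw}=x_{wv}$ is $\langle M_{vw}F\rangle_x$.
\item[(G2)] If $F$ and $F'$ are even, and every entry in \eqref{eq:wick} which pairs a generator of $F$ with a generator of $F'$ vanishes, then $\langle FF'\rangle_x=\langle F\rangle_x\langle F'\rangle_x$.
\item[(G3)] If all entries of $x$ equal $1$, then erasing the copies does not change $\langle F\rangle_x$.
\end{enumerate}

Let $\Psi$ be the $\lambda_1'\times\lambda_1$ matrix with $(i,\alpha)$ entry $\psi_{(i,\alpha)}$, and let $\bar\Psi$ be the $\lambda_1\times\lambda_1'$ matrix with $(\alpha,i)$ entry $\bar\psi_{(i,\alpha)}$. In both matrices the entry is $0$ if $(i,\alpha)\notin\lambda$. Set
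\[
P_\ell^\lambda:=\Tr\big((\Psi\bar\Psi)^\ell\big),
\]
and define $P^\nu_\ell$ in the same way from the boxes of $\nu$. These elements are even, so they commute.

\begin{lemma}\label{lm:grassmann}
For all $\ell_1,\dots,\ell_r\ge1$ we have $\langle P^\lambda_{\ell_1}\cdots P^\lambda_{\ell_r}\rangle=\Sigma_{\ell_1,\dots,\ell_r}(\lambda)$, and likewise for $\nu$.
\end{lemma}

\begin{proof}
Let $\pi\in S_K$ have cycle lengths $\ell_1,\dots,\ell_r$. Then
\[
P^\lambda_{\ell_1}\cdots P^\lambda_{\ell_r}=\sum_{i,\alpha}\prod_{t\in[K]}\psi_{(i_t,\alpha_t)}\bar\psi_{(i_{\pi(t)},\alpha_t)}.
\]
If $K>n$, every product repeats a generator and vanishes. Otherwise, expand the determinant \eqref{eq:wick}. A permutation $\sigma$ contributes $\sgn(\sigma)$ exactly when all $(i_t,\alpha_t)$ lie in $\lambda$ and $(i_{\sigma(t)},\alpha_{\sigma(t)})=(i_{\pi(t)},\alpha_t)$ for all $t$. The number of such pairs $(i,\alpha)$ is $N^\lambda(\sigma^{-1},\sigma\pi^{-1})$. Now apply Theorem \ref{thm:SF} to $\pi^{-1}$.
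\end{proof}

\subsection{Zeros of Polynomials}

We recall Szeg\H{o}'s composition theorem \cite[Section 16]{Mar66}. Suppose that $\sum_{K\le n}\binom nKf_Ku^K$ has no zeros in $|u|<r_1$, and $\sum_{K\le n}\binom nKg_Ku^K$ has no zeros in $|u|<r_2$. Then $\sum_{K\le n}\binom nKf_Kg_Ku^K$ has no zeros in $|u|<r_1r_2$. It allows us to exchange powers of $n$ for falling factorials.

\begin{lemma}\label{lm:szego}
If $\sum_{K\le n}a_K(u/n)^K$ has no zeros in $|u|\le5$, then $\sum_{K\le n}a_K/(n)_K\ne0$.
\end{lemma}

\begin{proof}
Take $g_K=n^K/(n)_K$, so that $g(u):=\sum_{K\le n}\binom nKg_Ku^K=\sum_{K\le n}(nu)^K/K!$. Since $e^{5/4}<4$, for $|u|\le1/4$ we have
\[
|e^{nu}-g(u)|\le4^{-n}e^n<e^{-n/4}\le|e^{nu}|.
\]
So $g$ has no zeros there. Apply the composition theorem with $r_1=5$ and $r_2=1/4$, and evaluate at $u=1$.
\end{proof}

\section{Plethysm Coefficients: Proof of Theorems \ref{thm:positivity} and \ref{thm:expansion}}\label{sec:plethysm}

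\subsection{The Cycle Expansion}

A \textit{type} is a pair $\tau=(\ell,\kappa)$ with $\ell\in[d]$ and $\kappa\vdash D$, other than the pair $(1,(1^D))$. It describes a cycle of $\ell$ blocks of size $D$ whose return map has cycle type $\kappa$. If $\kappa$ has $c$ parts, we define
\[
w_\tau:=\frac{\chi^\mu(\kappa)}{\ell z_\kappa}\Big(\frac{D!}{f^\mu}\Big)^{\ell},\qquad V_\tau:=P^\nu_\ell\prod_{j=1}^cP^\lambda_{\ell\kappa_j},\qquad|\tau|:=(D+1)\ell.
\]
Each monomial of $V_\tau$ has $|\tau|$ unbarred and $|\tau|$ barred generators. For types $\tau_i=(\ell_i,\kappa^i)$ write $t=\ell_1+\dots+\ell_r$. By Lemma \ref{lm:grassmann} and (G2),
\begin{equation}\label{eq:V-moments}
\langle V_{\tau_1}\cdots V_{\tau_r}\rangle=\Sigma_{\ell_1,\dots,\ell_r}(\nu)\,\Sigma_{\ell_1\kappa^1,\dots,\ell_r\kappa^r}(\lambda),
\end{equation}
which vanishes if $t>d$. The polynomial from the introduction is
\begin{equation}\label{eq:Z}
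Z(z):=\sum_{r\ge0}\frac{z^r}{r!}\sum_{\substack{\tau_1,\dots,\tau_r\\ t\le d}}\frac{w_{\tau_1}\cdots w_{\tau_r}}{(n)_{Dt}}\,\langle V_{\tau_1}\cdots V_{\tau_r}\rangle.
\end{equation}

\begin{lemma}\label{lm:cycle-expansion}
We have $\Pl(\lambda;\nu,\mu)=\mathcal M(\lambda;\nu,\mu)\,Z(1)$.
\end{lemma}

\begin{proof}
Summing over $\rho\vdash d$ with weight $z_\rho^{-1}$ is the same as summing over compositions $(\ell_1,\dots,\ell_q)$ of $d$ with weight $(q!\,\ell_1\cdots\ell_q)^{-1}$. So Fact 1 gives
\[
\Pl=\sum_{q}\frac1{q!}\sum_{\substack{\ell_1+\dots+\ell_q=d\\ \kappa^1,\dots,\kappa^q\vdash D}}\chi^\nu(\ell_1,\dots,\ell_q)\,\chi^\lambda(\ell_1\kappa^1,\dots,\ell_q\kappa^q)\prod_{i=1}^q\frac{\chi^\mu(\kappa^i)}{\ell_iz_{\kappa^i}}.
\]
Suppose $r$ of the pairs $(\ell_i,\kappa^i)$ are types, and their lengths add up to $t$. The other $d-t$ pairs equal $(1,(1^D))$, and each contributes $f^\mu/D!$ to the product. Choosing their positions turns $1/q!$ into $1/(r!\,(d-t)!)$. Finally, by \eqref{eq:V-moments}, the product of the characters of $\nu$ and $\lambda$ equals
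\[
\frac{f^\nu f^\lambda}{(d)_t\,(n)_{Dt}}\,\langle V_{\tau_1}\cdots V_{\tau_r}\rangle.
\]
Since $(d)_t(d-t)!=d!$, collecting the factors gives the claim.
\end{proof}

\subsection{The Pivot Process}

We will explore the factors of \eqref{eq:V-moments} starting from the first one, which we call the pivot. A \textit{defect} is a merger between the cluster of the pivot and a new factor. The following process records the weight with which the cluster can take part in the next defect.

\begin{definition}
Let $k_1,k_2,\dots$ be positive numbers, and let $s_1,s_2,\dots$ be independent and uniform on $[0,1]$. The \textit{pivot process} with increments $(k_j)$ is the Markov process
\[
A_1=k_1,\qquad A_{j+1}=s_jA_j+k_{j+1}.
\]
Explicitly, $A_j=\sum_{i\le j}k_i\,s_i\cdots s_{j-1}$, where an empty product equals $1$.
\end{definition}

The worst case bound $A_j\le k_1+\dots+k_j$ would make the product $A_1\cdots A_{q-1}$ factorially large. On average it is only exponentially large. This is a probabilistic form of a classical estimate for cluster expansions, see \cite{BF78,Bry86}.

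\begin{lemma}\label{lm:process}
For every $q\ge1$ we have $\E[A_1\cdots A_{q-1}]\le e^{k_1+\dots+k_q}$.
\end{lemma}

\begin{proof}
By the Markov property,
\[
\E\big[A_je^{A_{j+1}}\,\big|\,A_1,\dots,A_j\big]=e^{k_{j+1}}\int_0^1A_je^{sA_j}\,ds\le e^{k_{j+1}}e^{A_j}.
\]
Hence $A_1\cdots A_{j-1}\exp(A_j-k_1-\dots-k_j)$ is a supermartingale starting at $1$. The claim follows because $A_q\ge0$.
\end{proof}

The variables $s_j$ also define a symmetric matrix $x(s_1,s_2,\dots)$, with entries
\[
x_{ij}=s_is_{i+1}\cdots s_{j-1}\qquad(i\le j).
\]
It is the Gram matrix of the unit vectors $u_1=e_1$ and $u_{j+1}=s_ju_j+(1-s_j^2)^{1/2}e_{j+1}$.

\subsection{Outline of the Proof}

By Lemma \ref{lm:cycle-expansion}, we need to understand $Z(1)$. We will show that $Z$ has no zeros in a disc of radius greater than $1$. By Lemma \ref{lm:szego} we may replace $(n)_{Dt}$ in \eqref{eq:Z} by a power, and the sum then takes the form $\langle e^V\rangle$, where $V$ is a linear combination of the $V_\tau$.

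In Subsection \ref{sec:defects} we cut repeatedly at the first defect. This writes $\log\langle e^V\rangle$ as a series whose $q$th term has $q-1$ defects. The $j$th defect costs at most $Lk_{j+1}A_j/d$, where $k_j=|\tau_j|$. Lemma \ref{lm:process} then bounds the series by a geometric one. The bound on the cost of the defects is Proposition \ref{prop:merger}, which we prove last, in Subsection \ref{sec:fock}.

\subsection{Decomposition at the First Defect}\label{sec:defects}

Fix complex numbers $y_\tau$ and put $V=\sum_\tau y_\tau V_\tau$. Let $V^{(v)}$ and $V_\tau^{(v)}$ denote the same elements written in the generators of copy $v$. Define
\[
Q_j:=\sum_{i\le j}s_i\cdots s_{j-1}\,M_{i,j+1},\qquad T_q:=\E\Big[\big\langle Q_1\cdots Q_{q-1}\,V^{(1)}\cdots V^{(q)}\big\rangle_{x(s_1,\dots,s_{q-1})}\Big].
\]
The next lemma is the interpolation of \cite{BF78}, which was applied to fermions by Lesniewski \cite{Les87}. Note that $\langle e^{zV}\rangle$ is a polynomial in $z$, since $V$ is nilpotent.

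\begin{lemma}\label{lm:first-defect}
As formal power series, $\langle e^{zV}\rangle=\exp\big(\sum_{q\ge1}T_qz^q/q\big)$.
\end{lemma}

\begin{proof}
Fix $r\ge1$, and for $q\le r$ set
\[
R_q:=\E\Big[\big\langle Q_1\cdots Q_{q-1}\,V^{(1)}\cdots V^{(r)}\big\rangle_{x(s_1,\dots,s_{q-1},1,\dots,1)}\Big].
\]
Then $R_r=T_r$, and $R_1=\langle V^r\rangle$ by (G3).

For $q<r$, replace the $q$th argument of $x$ by a variable $s_q$, and apply the fundamental theorem of calculus on $[0,1]$. At $s_q=0$ the first $q$ copies decouple from the others, so by (G2) and (G3) the boundary term is $T_q\langle V^{r-q}\rangle$. By (G1), differentiating in $s_q$ inserts the operator
\[
\sum_{j>q}\sum_{i\le q}s_i\cdots s_{q-1}M_{ij}.
\]
The rest of the expression is symmetric in the copies $q+1,\dots,r$, so every $j$ contributes the same amount as $j=q+1$. Therefore
\[
R_q=T_q\langle V^{r-q}\rangle+(r-q)R_{q+1}.
\]
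Iterating, we obtain
\[
\frac{\langle V^r\rangle}{(r-1)!}=\sum_{q=1}^rT_q\,\frac{\langle V^{r-q}\rangle}{(r-q)!}.
\]
This says that the logarithmic derivative of $\langle e^{zV}\rangle$ is $\sum_qT_qz^{q-1}$.
\end{proof}

For a type $\tau=(\ell,\kappa)$, let
\[
\omega_\tau:=2d\,(2h(\nu))^{\ell-1}\prod_j2n\,(2h(\lambda))^{\ell\kappa_j-1}.
\]

\begin{prop}\label{prop:merger}
For all types $\tau_1,\dots,\tau_q$,
\begin{equation}\label{eq:no-defects}
|\langle V_{\tau_1}\cdots V_{\tau_q}\rangle|\le\omega_{\tau_1}\cdots\omega_{\tau_q}.
\end{equation}
Moreover, if $x$ is the Gram matrix of $q$ real unit vectors, and $i_j\in[j]$ for each $j<q$, then
\begin{equation}\label{eq:defects}
\Big|\big\langle M_{i_1,2}\cdots M_{i_{q-1},q}\,V^{(1)}_{\tau_1}\cdots V^{(q)}_{\tau_q}\big\rangle_x\Big|\le\omega_{\tau_1}\cdots\omega_{\tau_q}\prod_{j=1}^{q-1}\frac{L\,|\tau_{i_j}|\,|\tau_{j+1}|}{d}.
\end{equation}
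\end{prop}

For the rest of this subsection we take Proposition \ref{prop:merger} as given.

\begin{lemma}\label{lm:nonvanishing}
If $\gamma:=\frac Ld\sum_\tau|y_\tau|\,\omega_\tau\,e^{2|\tau|}<1$, then $\langle e^V\rangle\ne0$.
\end{lemma}

\begin{proof}
Expand each $V^{(v)}$ and each $Q_j$ in the definition of $T_q$, and apply \eqref{eq:defects}. For fixed types, the sum over $i_j$ produces $\sum_{i\le j}|\tau_i|\,s_i\cdots s_{j-1}=A_j$, the pivot process with increments $k_j=|\tau_j|$. By Lemma \ref{lm:process} and the inequality $|\tau|\le e^{|\tau|}$,
\[
|T_q|\le\Big(\frac Ld\Big)^{q-1}\sum_{\tau_1,\dots,\tau_q}\E[A_1\cdots A_{q-1}]\prod_{j=1}^q|y_{\tau_j}|\,\omega_{\tau_j}|\tau_j|\le\frac dL\,\gamma^q.
\]
So the series in Lemma \ref{lm:first-defect} has radius of convergence greater than $1$, and we may set $z=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:expansion}]
Put $\beta:=(D!)^2\,5^D(2e^2)^{D+1}$, $C_D:=6\beta^2$ and $R:=(C_DL\delta)^{-1}$. By hypothesis $R>1$, and so $\beta\delta\le1/2$.

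\textbf{Step 1:} We bound the total weight of the types. Let $\theta=h(\lambda)/n\le1$. If $\tau=(\ell,\kappa)$ and $\kappa$ has $c$ parts, then
\[
n^{-D\ell}\omega_\tau=2^{(D+1)\ell}\,d\,\big(h(\nu)\theta^D\big)^{\ell-1}\theta^{D-c}\le2^{(D+1)\ell}\,d\,\delta^{\max(1,\ell-1)},
\]
where we used that $c<D$ when $\ell=1$. Also $|w_\tau|\le(D!)^\ell$, and there are at most $D!$ choices of $\kappa$. Hence
\begin{equation}\label{eq:total-weight}
\sum_\tau|w_\tau|\Big(\frac5n\Big)^{D\ell}\omega_\tau\,e^{2|\tau|}\le d\sum_{\ell\ge1}\beta^\ell\delta^{\max(1,\ell-1)}\le3\beta^2d\,\delta=\tfrac12C_D\,d\,\delta.
\end{equation}

\textbf{Step 2:} We show that $Z(z)\ne0$ for $|z|\le R$. For $|u|\le5$, take $y_\tau=z\,w_\tau(u/n)^{D\ell}$. By \eqref{eq:total-weight} we have $\gamma\le1/2$, so $\langle e^V\rangle\ne0$ by Lemma \ref{lm:nonvanishing}. Expanding the exponential shows that $\langle e^V\rangle$ is the sum \eqref{eq:Z} with $1/(n)_{Dt}$ replaced by $(u/n)^{Dt}$. This is a polynomial in $u$ of degree at most $n$, so Lemma \ref{lm:szego} gives $Z(z)\ne0$.

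\textbf{Step 3:} We bound the $b_j$. For $K\le n$ we have $(n)_K\ge(n!)^{K/n}\ge(n/5)^K$. Together with \eqref{eq:no-defects} and \eqref{eq:total-weight}, this gives
\[
|Z(z)|\le\exp\big(\tfrac12C_D\,d\,\delta\,|z|\big).
\]
Thus $\log Z$ is analytic on $|z|\le R$, vanishes at $0$, and has real part at most $\frac12C_Dd\delta R$. Carath\'eodory's coefficient inequality bounds $|b_j|R^j$ by twice this quantity, which is the stated bound. Since $R>1$, we have $Z(1)=\exp\sum_jb_j$, and Lemma \ref{lm:cycle-expansion} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:positivity}]
The hypothesis reads $Lh(\nu)\theta^D\le c_D$. Since $h(\nu)\ge\sqrt d$, it implies
\[
L\theta\le c_D^{1/D}\,d^{-1/(2D)}\big(1+\log_2(Dd)\big).
\]
The factor multiplying $c_D^{1/D}$ is bounded uniformly in $d$. So $C_DL\delta<1$ if $c_D$ is small enough, and Theorem \ref{thm:expansion} shows that the coefficient is nonzero.
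\end{proof}

\subsection{Proof of Proposition \ref{prop:merger}}\label{sec:fock}

Operators $(\gamma_b)$ on a Hilbert space satisfy the \textit{canonical anticommutation relations} (CAR) if $\gamma_b\gamma_c+\gamma_c\gamma_b=0$ and $\gamma_b\gamma_c^*+\gamma_c^*\gamma_b=\mathbf 1_{b=c}$. Each $\gamma_b$ then has norm $1$. A finite family of this kind generates a full matrix algebra, so the norm of a block matrix built from the $\gamma_b$ does not depend on how they are realized.

We begin with two norm estimates. They are stated for $\lambda$, and apply equally to $\lambda'$, $\nu$ and $\nu'$. For a $\lambda_1'\times\lambda_1$ block matrix $X$, let $X_\lambda$ be the matrix obtained by setting the entries outside $\lambda$ to zero.

\begin{lemma}\label{lm:CAR}
If the entries of the $\lambda_1'\times\lambda_1$ block matrix $G=(\gamma_{i\alpha})$ satisfy the CAR, then $\|G_\lambda\|\le\sqrt{h(\lambda)}$.
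\end{lemma}

\begin{proof}
Put $N=\lambda_1'$, and realize the $\gamma_{i\alpha}$ as the annihilation operators on $\Lambda(\C^N\otimes\C^{\lambda_1})$. The relations give
\[
GG^*=\lambda_1I-J,\qquad J=\sum_{i,j}e_{ij}\otimes\sum_\alpha\gamma_{j\alpha}^*\gamma_{i\alpha}.
\]
On the $q$th exterior power, $\sum_\alpha\gamma^*_{j\alpha}\gamma_{i\alpha}$ is the sum over the $q$ tensor factors of $e_{ji}\otimes I$ acting in that factor. So on $\C^N\otimes\Lambda^q(\C^N\otimes\C^{\lambda_1})$, the operator $J$ is the restriction of $(0\,1)+\dots+(0\,q)$, acting on the $\C^N$ factors only. By Fact 3, $\|G\|^2\le\lambda_1+N-1=h(\lambda)$.

Changing the signs of the entries outside $\lambda$ preserves the CAR, and so gives a matrix $G'$ obeying the same bound. Finally, $G_\lambda=(G+G')/2$.
\end{proof}

The second estimate is the usual dyadic bound for triangular truncation \cite{KP70}.

\begin{lemma}\label{lm:truncation}
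For every block matrix $X$ we have $\|X_\lambda\|\le(1+\log_2v(\lambda))\|X\|$.
\end{lemma}

\begin{proof}
The diagram has $v(\lambda)$ corners. Remove the rectangle spanned by the box $(1,1)$ and a middle corner. The restriction of $X$ to this rectangle has norm at most $\|X\|$. What remains consists of two diagrams, possibly empty, each with at most $v(\lambda)/2$ corners. They share no row and no column, so the norm of the remainder is the larger of their two norms. The claim follows by induction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:merger}]
\textbf{Step 1:} We realize $\langle\cdot\rangle_x$ as a state, by the doubling construction of Osterwalder and Schrader \cite{OS73}. Write $x_{vw}=u_v\cdot u_w$ with unit vectors $u_v\in\mathbb R^q$. On the fermionic Fock space over $\C^{\mathcal B}\otimes\C^q\otimes\C^2$, let $a_b^v$ and $c_b^v$ be the annihilation operators of the vectors $e_b\otimes u_v\otimes e_1$ and $e_b\otimes u_v\otimes e_2$. The operators
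\[
\psi_b^v:=a_b^v+(c_b^v)^*,\qquad\bar\psi_b^v:=(a_b^v)^*-c_b^v
\]
all anticommute, so they define a representation of our exterior algebra. In the vacuum state, $\psi_b^v\bar\psi_{b'}^w$ has expectation $\mathbf 1_{b=b'}x_{vw}$, while a product of two barred or two unbarred operators has expectation $0$. By Wick's theorem the vacuum state is $\langle\cdot\rangle_x$. In particular,
\[
|\langle F\rangle_x|\le\|F\|.
\]

For each fixed $v$, both $(\psi^v_b/\sqrt2)_b$ and $(\bar\psi_b^v/\sqrt2)_b$ satisfy the CAR. Lemma \ref{lm:CAR}, applied to $\lambda$ and $\lambda'$, gives
\begin{equation}\label{eq:letter-norm}
\|\Psi^v\|\le\sqrt{2h(\lambda)},\qquad\|\bar\Psi^v\|\le\sqrt{2h(\lambda)}.
\end{equation}
Row $i$ of $\Psi^v$ and column $i$ of $\bar\Psi^w$ each have $\lambda_i$ nonzero entries, and so have norm at most $\sqrt{2\lambda_i}$. Hence, for any block matrix $X$,
\begin{equation}\label{eq:trace-norm}
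\|\Tr(\Psi^vX\bar\Psi^w)\|\le\sum_i2\lambda_i\|X\|=2n\|X\|,
\end{equation}
where $\Tr$ is the sum of the diagonal blocks. It follows that $\|P_\ell^\lambda\|\le2n(2h(\lambda))^{\ell-1}$. The same bounds hold for $\nu$, with $d$ in place of $n$. Thus $\|V_\tau\|\le\omega_\tau$, which proves \eqref{eq:no-defects}.

\textbf{Step 2:} We expand the merger operators. View each trace $P_\ell$ as a cyclic word in $2\ell$ alternating letters $\Psi,\bar\Psi$, and call $\ell$ its length. By the Leibniz rule, $M_{vw}$ acts as a sum of \textit{contractions}. A contraction picks one letter from copy $v$ and one from copy $w$, one barred and one unbarred, belonging to the same diagram. It deletes the two letters and requires their indices to be the same box of that diagram. Its sign depends only on the positions of the letters.

So the element in \eqref{eq:defects} is a sum of at most $\prod_j2|\tau_{i_j}||\tau_{j+1}|$ terms, each with $q-1$ contractions. The edges $\{i_j,j+1\}$ form a tree on $[q]$. Therefore, in each term, the contractions form a forest whose vertices are the traces. Since all generators anticommute, we may reorder the remaining letters at the cost of one overall sign, which does not depend on the summation indices. In particular, each term is, up to sign, a product over the components of its forest.

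\textbf{Step 3:} We claim that a component $F$ consisting of $p$ traces for the diagram $\lambda$, of lengths $l_1,\dots,l_p$, satisfies
\begin{equation}\label{eq:component}
\|F\|\le L^{p-1}\cdot2n\,(2h(\lambda))^{\sum_t(l_t-1)}=\Big(\frac L{2n}\Big)^{p-1}\prod_{t=1}^p2n\,(2h(\lambda))^{l_t-1}.
\end{equation}
We prove this allowing every letter to come from an arbitrary copy.

Suppose first that $p\ge2$ and some leaf has length $1$. Such a leaf has the form $\sum_b\psi_b^v\bar\psi_b^w$. Up to sign, its contraction replaces the contracted letter of its neighbor by an uncontracted letter of the same kind. This removes one trace and leaves $\sum_t(l_t-1)$ unchanged. By induction we may therefore assume that $p=1$, or that every leaf has length at least $2$.

Root the tree at a leaf, or at the only trace if $p=1$. A leaf of length at least $2$ has three consecutive uncontracted letters. So in both cases we can rotate the root word to begin with an uncontracted $\Psi$ and end with an uncontracted $\bar\Psi$.

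Now evaluate the other traces, working toward the root. For each of them, let $X$ be the matrix product of its $2l_t-1$ letters other than the one contracted with its parent, read cyclically starting after that letter. Summing over the internal indices of this trace replaces the contracted letter of the parent by $X_\lambda$ if that letter is unbarred, and by $X_{\lambda'}$ if it is barred. By Step 2, this changes $F$ only by an overall sign.

In the end $F=\pm\Tr(\Psi^vY\bar\Psi^w)$. The matrix $Y$ is built, using matrix products and $p-1$ truncations, from the other uncontracted letters. There are
\[
2\sum_tl_t-2(p-1)-2=2\sum_t(l_t-1)
\]
of these. Now \eqref{eq:letter-norm}, \eqref{eq:trace-norm} and Lemma \ref{lm:truncation} give \eqref{eq:component}.

\textbf{Step 4:} Components for the diagram $\nu$ satisfy \eqref{eq:component} with $d$ and $h(\nu)$ in place of $n$ and $h(\lambda)$. Since $d\le n$, multiplying over the components bounds the norm of each term by $(L/2d)^{q-1}\omega_{\tau_1}\cdots\omega_{\tau_q}$. Summing over the terms counted in Step 2 gives \eqref{eq:defects}.
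\end{proof}

\begin{remark}
Step 1 and Lemma \ref{lm:grassmann} already bound individual characters. For diagrams with $h(\lambda)=O(\sqrt n)$, the resulting bound is the one conjectured by Moore and Russell and proved by Teyssier \cite{Tey26}. We use it only as a tool. Positivity comes from the estimate \eqref{eq:defects}.
\end{remark}

\section{Forms of Odd Degree: Proof of Theorem \ref{thm:forms}}\label{sec:forms}

Fix an odd $D\ge3$. A nonzero homogeneous $\SL_m$-invariant $F$ on $\mathrm{Sym}^D\C^m$ satisfies $F(g\cdot w)=(\det g)^kF(w)$ for all $g\in\mathrm{GL}_m$, for an integer $k$ called its \textit{weight}. Its degree is $d=mk/D$. We call $k\ge1$ \textit{admissible} for $m$ if $D$ divides $mk$, and we then write
\[
I(m,k):=\Pl((k^m);(d),(D))
\]
for the dimension of the space of invariants of weight $k$. We set $I(0,k)=1$. Multiplying invariants shows that the set of weights which occur is closed under addition.

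We use the following classical results.

\smallskip
\noindent\textbf{Fact 4.} The invariants of the binary cubic are generated by the discriminant, which has weight $6$. The invariants of the ternary cubic are generated by two invariants of weights $4$ and $6$. See \cite[Chapter 10]{Dol03}.

\smallskip
\noindent\textbf{Fact 5.} A nonsingular form of degree $D\ge3$ has a closed $\SL_m$-orbit, and distinct closed orbits are separated by invariants \cite{MFK94}.

\smallskip
\noindent\textbf{Fact 6.} If $m\ge2$ and $(D,m)\notin\{(3,2),(3,3)\}$, then a general form of odd degree $D\ge3$ is fixed only by scalar matrices. For $m=2$ this says that five or more general points of $\mathbb P^1$ have no projective symmetry. For $m\ge3$ see \cite{MM63,Poo05}.

\subsection{A Reflection Symmetry}

The next lemma is an instance of the rectangular symmetries of plethysm coefficients \cite{BOR15}. Its analogue for tensors is used in \cite{AY23}.

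\begin{lemma}\label{lm:reflection}
Let $k$ be admissible for $m$, and put $m^*=\binom{k-1}{D-1}-m$. If $m^*<0$, then $I(m,k)=0$. Otherwise $k$ is admissible for $m^*$, and $I(m,k)=I(m^*,k)$.
\end{lemma}

\begin{proof}
By Fact 2, $I(m,k)=\Pl((m^k);(1^d),(1^D))$. This is the dimension of the space of $\SL_k$-invariants in $\Lambda^dE$, where $E=\Lambda^D\C^k$. Now
\[
\dim E-d=\binom kD-\frac{mk}D=\frac{m^*k}{D}.
\]
If this is negative, then $\Lambda^dE=0$. Otherwise $\Lambda^dE$ and $\Lambda^{\dim E-d}E$ are dual $\SL_k$-modules, so their spaces of invariants have the same dimension.
\end{proof}

\subsection{Invariants of Large Weight}

\begin{prop}\label{prop:weights}
There are constants $c>0$ and $k_0$, depending only on $D$, with the following property. Suppose that $k\ge k_0$, that $0\le m\le ck^{D-1}$, and that $k$ is admissible for $m$. If $D=3$ and $m\in\{2,3\}$, suppose also that $k$ is even. Then $I(m,k)>0$.
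\end{prop}

\begin{proof}
For $m\ge1$, $\lambda=(k^m)$ and $\nu=(d)$, we have $L=1$, $h(\nu)\le km$ and $h(\lambda)/n\le2/\min(k,m)$. So with $c:=2^{-D}c_D$, Theorem \ref{thm:positivity} shows that $I(m,k)>0$ for admissible $k$ whenever
\begin{equation}\label{eq:rectangles}
\max(k,m)\le c\,\min(k,m)^{D-1}.
\end{equation}
Put $m_1:=\max(2D,3/c)$.

Case 1: $k\le m$. Then \eqref{eq:rectangles} is our hypothesis.

Case 2: $k>m\ge m_1$. Every admissible weight in $[m,3m]$ satisfies \eqref{eq:rectangles}, because $3m\le cm^2$. Let $k_1$ be the least admissible integer which is at least $m$. Then $k_1<m+D$, so $[k_1,2k_1]\subset[m,3m]$. Every admissible $k\ge k_1$ is the sum of a multiple of $k_1$ and an admissible integer in $[k_1,2k_1)$, and hence occurs as a weight.

Case 3: $m<m_1$. There are finitely many such $m$, so it suffices to treat one of them and all large $k$. The cases $m=0,1$ are trivial, and Fact 4 covers $(D,m)=(3,2)$ and $(3,3)$.

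For the other $m$, let $a$ be the greatest common divisor of the positive weights which occur. There is at least one such weight, that of the discriminant. The admissible integers are the multiples of $a_0:=D/\gcd(D,m)$, so $a_0$ divides $a$. Choose $g\in\mathrm{GL}_m$ whose determinant is a primitive $a$th root of unity, and let $w$ be a general form. Every invariant takes the same value at $w$ and at $g\cdot w$. By Fact 5, $g\cdot w=g'\cdot w$ for some $g'\in\SL_m$. By Fact 6, $(g')^{-1}g$ is a scalar $\xi$, and $\xi^D=1$. So $\det g=\xi^m$ has order dividing $a_0$, which shows that $a=a_0$. A set of positive integers which is closed under addition contains all large multiples of its greatest common divisor, so the proof is complete.
\end{proof}

\subsection{Proof of Theorem \ref{thm:forms}}

\begin{proof}
Suppose first that there is a nonzero invariant of weight $k\ge1$. Then $k$ is admissible, which is (i). Lemma \ref{lm:reflection} gives (ii), and also $I(m^*,k)>0$. Fact 4, applied to forms in $m^*$ variables, then gives (iii). So for every $m$, the stated value is a lower bound for $e(D,m)$.

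Now let $k$ be the least integer satisfying (i)--(iii), and let $k_1$ be the least integer satisfying (ii) alone. Any multiple of $2D$ which is at least $k_1$ satisfies all three conditions, so $k_1\le k<k_1+2D$. Since $k_1-1$ fails (ii),
\[
0\le m^*<\binom{k-1}{D-1}-\binom{k_1-2}{D-1}=O_D(k^{D-2}).
\]
As $m\to\infty$ we have $k\to\infty$. So for $m\ge m_0(D)$, both $k\ge k_0$ and $m^*\le ck^{D-1}$ hold. By Lemma \ref{lm:reflection}, $k$ is admissible for $m^*$, and (iii) supplies the parity hypothesis of Proposition \ref{prop:weights}. We conclude that
\[
I(m,k)=I(m^*,k)>0,
\]
and so $e(D,m)=mk/D$. The asymptotic formula follows from $k\sim k_1\sim((D-1)!\,m)^{1/(D-1)}$.
\end{proof}

\end{document}
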